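\documentclass[12pt]{amsart}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\numberwithin{equation}{section}

\usepackage{amsmath,amssymb}

\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cW}{{\mathcal W}}

\begin{document}

\title[The average $5$-torsion in characteristic five]{The average $5$-torsion of class groups \\ in characteristic five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The Cohen-Lenstra heuristics predict the average size of the $\ell$-torsion in the class groups of the quadratic extensions of a global field.  For function fields and $\ell\geq 5$, the published proofs of this prediction require the constant field to be large and of characteristic different from $\ell$.  We prove the prediction for $\ell=5$ over every global field of characteristic $5$, including ${\mathbb F}_5(t)$, with local conditions and a power saving in the error term.  The proof counts the fixed vectors of the Hasse-Witt operator by the circle method.
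\end{abstract}
\maketitle

\section{Introduction}

Let $q$ be a power of $5$, let $X$ be a smooth, projective, geometrically connected curve of genus $\gamma$ over $\Fq$, and let $K$ be its function field.  Let $S$ be a finite, possibly empty, set of places of $K$.  For a finite extension $E$ of $K$, denote by $\Cl_S(E)$ the quotient of the divisor class group of $E$ by the classes of the places above $S$.  When $E/K$ is quadratic, the relative class group
\[ \Cl_S(E/K) = \ker\big({\rm Norm}:\Cl_S(E)\to\Cl_S(K)\big) \]
is finite.  If $K=\Fq(t)$ and $E$ is the function field of a hyperelliptic curve, it is the group of rational points of the Jacobian when $S=\emptyset$, and the ideal class group of the integral closure of $\Fq[t]$ in $E$ when $S=\{\infty\}$.

Fix a finite set of places $T\supseteq S$ and, for each $v\in T$, a quadratic \'etale $K_v$-algebra $E_v$.  Let $u$ be the number of $v\in S$ for which $E_v$ is split.  Let ${\mathcal E}_n$ be the set of quadratic extensions $E/K$ whose discriminant has degree $2n$ and which satisfy $E\otimes K_v\cong E_v$ for all $v\in T$.  We shall see that $|{\mathcal E}_n|\asymp q^{2n}$ for large $n$.  The heuristics of Cohen, Lenstra, and Martinet\cite{CL,CM} predict that the average of $|\Cl_S(E/K)[5]|$ over ${\mathcal E}_n$ tends to $1+5^{-u}$.  They were carried over to function fields by Friedman and Washington\cite{FW}, and to torsion of order equal to the characteristic by Cais, Ellenberg, and Zureick-Brown\cite{CEZB}; for the role of local conditions see Wood\cite{W}.  In this paper we prove the prediction, with no hypothesis on $q$.

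\begin{theorem}\label{main}
For every global field $K$ of characteristic $5$ we have
\[ \frac{1}{|{\mathcal E}_n|}\sum_{E\in{\mathcal E}_n} \big|\Cl_S(E/K)[5]\big| = 1+5^{-u}+O(q^{-n/300})\quad\text{as $n\to\infty$.} \]
\end{theorem}

Thus over ${\mathbb F}_5(t)$ the average is $2$ for imaginary quadratic fields and $6/5$ for real quadratic fields.  A nontrivial $5$-torsion group has at least five elements, so Theorem~\ref{main} has the following consequence.

\begin{corollary}
The proportion of $E\in{\mathcal E}_n$ for which $|\Cl_S(E/K)|$ is prime to $5$ is at least $1-\frac{1}{4}5^{-u}-o(1)$.
\end{corollary}

The average of the $3$-torsion was found by Davenport and Heilbronn\cite{DH} over ${\mathbb Q}$ and by Datskovsky and Wright\cite{DW} over global fields of characteristic other than $2$ and $3$.  Building on work of Ellenberg, Venkatesh, and Westerland\cite{EVW}, Landesman and Levy\cite{LL} computed the moment over $\Fq(t)$ attached to any abelian group $H$ of odd order, provided that $q$ is prime to $2|H|$ and large in terms of $H$.  For torsion of order equal to the characteristic, Achter\cite{A} has results in which the genus is fixed and $q\to\infty$.  Garton, Thunder, and Weir\cite{GTW} fix $q$ and use the Cartier operator to study $a$-numbers of hyperelliptic curves in characteristic~$3$.  None of these results gives the average of the $5$-torsion over a fixed field of characteristic $5$.  We refer to Ellenberg\cite{E} for a survey.

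The proof begins with the description of unramified cyclic covers of degree $5$ due to Hasse and Witt\cite{HW}.  Let $L$ be a line bundle of degree $n\geq 1$ on $X$, and put
\[ N=q^n,\qquad V=H^1(X,L^{-1}),\qquad \cF=H^0(X,L^2). \]
The absolute Frobenius sends $\alpha\in V$ to a class $\alpha^5\in H^1(X,L^{-5})$.  For $f\in\cF$, the Hasse-Witt operator of the double cover $y^2=f$ acts on $V$ by $\alpha\mapsto f^2\alpha^5$.  Set
\[ h(f) = \big|\{\alpha\in V\mid f^2\alpha^5=\alpha\}\big|. \]
We write $\omega(B)$ for the number of closed points in the support of a divisor~$B$.

\begin{lemma}\label{class}
Let $f\in\cF$ be nonzero and write $\dv f=D+2B$ with $D,B\geq 0$ and $D$ reduced.  If $D=0$, then $h(f)\ll 5^{\omega(B)}$.  If $D\neq 0$ and $E=K(\sqrt{f})$, then
\[ h(f) = 5^s\,\big|\Cl_{{\rm supp}\,B}(E/K)[5]\big|, \]
where $s$ is the number of points of ${\rm supp}\,B$ that split in $E$.
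\end{lemma}

For an effective divisor $R$, let $V_R$ be the kernel of $V\to H^1(X,L^{-1}(R))$.  For $\alpha\in V$, let $\rho(\alpha)$ be the least degree of an effective divisor $R$ with $\alpha\in V_R$.  The classes with $\rho(\alpha)<n/5$ play the part of the major arcs, and the fixed vectors among them can be written down.  The remaining fixed vectors are counted by
\[ m(f) = \big|\{\alpha\in V\mid \text{$f^2\alpha^5=\alpha$ and $\rho(\alpha)\geq n/5$}\}\big|. \]
On any finite field $k$ of characteristic $5$, let $\psi(x)=\exp(2\pi i\Tr_{k/{\mathbb F}_5}(x)/5)$.  Theorem~\ref{main} will be deduced from the following estimate.

\begin{theorem}\label{key}
For every $\Fq$-linear form $\lambda$ on $\cF$ and every $\varepsilon>0$,
\[ \sum_{f\in\cF}\big(m(f)-1\big)\psi\big(\lambda(f)\big)\ll N^{2-1/142+\varepsilon}. \]
\end{theorem}

In characteristic $p$ the Hasse-Witt operator has degree $(p-1)/2$ in $f$, so for $p=5$ the sums over $f$ are quadratic Gauss sums.  Taking their absolute values gives an error term of about the size of the main term.  To do better we use Jutila's overlapping arcs\cite{J}, with factorable moduli as in Munshi\cite{M}, and then the $q$-analogue of van der Corput's method of Heath-Brown\cite{HB} and Graham and Ringrose\cite{GR}.  The latter method was applied to $3$-torsion in class groups by Pierce\cite{P}, and arcs indexed by divisors on a curve appear in Hase-Liu\cite{HL}.  Our argument does not treat $p\geq 7$ or the higher moments.

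Section 2 contains the proof of Lemma~\ref{class} and the treatment of the major arcs.  Theorem~\ref{key} is proved in Sections 3--6.  In Section 7 we sieve to obtain Theorem~\ref{main}, in a form that also allows linear conditions on $f$.  Throughout, implied constants may depend on $X$, $T$, and $\varepsilon$, but not on $L$ or $\lambda$.  We write $\EE$ for the average over a finite set.  We shall use freely that $X$ has $O(q^e)$ effective divisors of degree $e$, and that an effective divisor $B$ of degree $O(n)$ has $O(N^\varepsilon)$ effective subdivisors and satisfies $5^{\omega(B)}\ll N^\varepsilon$.

\section{Proof of Lemma \ref{class}}

Regard $f$ as a section of $L(-B)^2$ with divisor $D$.  It defines a smooth double cover $\pi:Y\to X$ with $\pi_*\cO_Y=\cO_X\oplus L^{-1}(B)$.  Let $\iota$ be the involution of the cover, and let a superscript $-$ denote the $(-1)$-eigenspace of $\iota$.  Let $Z=\pi^{-1}({\rm supp}\,B)$ and let $j$ be the inclusion of its complement in $Y$.  In the \'etale topology there is an exact sequence
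\[ 0\to j_!\Z/5\to\cO_Y(-\pi^*B)\xrightarrow{x\mapsto x^5-x}\cO_Y(-\pi^*B)\to 0. \]
Away from $Z$ this is the Artin-Schreier sequence.  At the points of $Z$ it is exact because $x\mapsto x^5-x$ is bijective on every proper ideal of a henselian local ring of characteristic $5$.  We have $\big(\pi_*\cO_Y(-\pi^*B)\big)^-=L^{-1}$, and the fifth power map of $\cO_Y$ acts on this sheaf by $x\mapsto f^2x^5$.  Since $H^0(X,L^{-1})=0$, it follows that
\[ h(f)=|H^1(Y,j_!\Z/5)^-|. \]
We compute this group from the exact sequence
\begin{multline}\label{long}
H^0(Y,\Z/5)^-\to H^0(Z,\Z/5)^-\to H^1(Y,j_!\Z/5)^- \\ \to H^1(Y,\Z/5)^-\to H^1(Z,\Z/5)^-.
\end{multline}
The second term has order at most $5^{\omega(B)}$.  If $D=0$, then $Y$ is one of the finitely many \'etale double covers of $X$, and the first assertion of the lemma follows.

Suppose $D\neq 0$, so that $Y$ is connected with function field $E$.  For any finite set $S'$ of places of $K$, the $5$-primary part of $\Cl_{S'}(E/K)$ is $(\Cl_{S'}(E)\otimes\Z_5)^-$.  Hence
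\begin{multline}\label{chars}
\big|\Cl_{S'}(E/K)[5]\big| = \\ \big|\{\xi\in{\rm Hom}(\Pic Y,\Z/5)^-\mid \text{$\xi$ kills the places above $S'$}\}\big|.
\end{multline}
By unramified class field theory, the group on the right with $S'={\rm supp}\,B$ is the kernel of the last map in (\ref{long}).  The first term of (\ref{long}) vanishes and the second has order $5^s$.  This proves Lemma~\ref{class}.

Note that a place of $E$ fixed by $\iota$ is killed by every $\xi\in{\rm Hom}(\Pic Y,\Z/5)^-$.  Thus (\ref{chars}) depends only on the split places in $S'$.  It is largest when $S'=\emptyset$.

We now turn to the major arcs.  Let ${\mathcal P}_R=H^0(X,L^{-1}(R)/L^{-1})$ be the space of principal parts of $L^{-1}$ with poles bounded by $R$.  Its image in $V$ is $V_R$, and the cohomology sequence shows that
\begin{equation}\label{RR}
{\mathcal P}_R\to V\ \text{is}\ \begin{cases}\text{injective} & \text{if $\deg R<n$,}\\ \text{surjective} & \text{if $\deg R>n+2\gamma-2$.}\end{cases}
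\end{equation}
Since $|{\mathcal P}_R|=q^{\deg R}$, we have
\begin{equation}\label{count}
|\{\alpha\in V\mid\rho(\alpha)=e\}|\ll q^{2e}.
\end{equation}

\begin{lemma}\label{major}
Suppose that $\dv f=D+2B$, where $D\neq 0$, $D+B$ is reduced, and $\deg B<n/5$.  Then $h(f)=5^s+m(f)$, with $s$ as in Lemma~$\ref{class}$.
\end{lemma}

\begin{proof}
Let $\alpha$ be represented by $x\in{\mathcal P}_R$ with $\deg R<n/5$.  The class $f^2\alpha^5-\alpha$ is represented by $f^2x^5-x\in{\mathcal P}_{5R}$, so by (\ref{RR}) it vanishes if and only if $f^2x^5=x$ as principal parts.  If this holds and $x$ has a pole of order $i\geq 1$ at $v$, then $5i-2\ord_v f=i$.  Therefore $\ord_v f=2i$, which forces $i=1$ and $v\in{\rm supp}\,B$.

At such a point, write $x=\beta/t$ and $f=f_2t^2+\cdots$ in terms of a uniformizer $t$ and a trivialization of $L$.  The equation becomes $f_2^2\beta^5=\beta$.  Since $-1$ is a square in ${\mathbb F}_5$, it has five solutions in the residue field if $f_2$ is a square, that is, if $v$ splits, and one solution otherwise.  The resulting $5^s$ elements of ${\mathcal P}_B$ give distinct classes with $\rho<n/5$.
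\end{proof}

\section{The exponential sums}

There are only finitely many line bundles of each degree, so in proving Theorem~\ref{key} we may assume that $n$ is large.  Let $\Omega$ be the canonical bundle and put $U=H^0(X,\Omega\otimes L)$.  Serre duality gives a perfect pairing of $V$ with $U$: if $\alpha$ is represented by the principal part $(x_v)$, then
\begin{equation}\label{pairing}
\langle\alpha,A\rangle=\sum_v\Tr_{k(v)/\Fq}{\rm res}_v(x_vA).
\end{equation}
We have $|U|=|V|\asymp N$ and $|\cF|\asymp N^2$.  Define
\[ W(\alpha,A)=\sum_{f\in\cF}\psi\big(\langle f^2\alpha^5,A\rangle+\lambda(f)\big) \]
and
\[ \Theta(\alpha)=\sum_{A\in U\setminus\{0\}}\psi\big(-\langle\alpha,A\rangle\big)W(\alpha,A). \]
Detect the equation $f^2\alpha^5=\alpha$ by the characters of $V$, and separate the term $A=0$.  By (\ref{count}), the proportion of $\alpha\in V$ with $\rho(\alpha)<n/5$ is $O(N^{-3/5})$, so we get
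\begin{equation}\label{start}
\sum_{f\in\cF}\big(m(f)-1\big)\psi\big(\lambda(f)\big)=\frac{1}{|V|}\sum_{\rho(\alpha)\geq n/5}\Theta(\alpha)+O(N^{7/5}).
\end{equation}

The size of the Gauss sums $W(\alpha,A)$ is governed by the kernel $J_\alpha$ of multiplication by $\alpha^5$,
\[ J_\alpha=\ker\big(H^0(X,\Omega\otimes L^3)\to H^1(X,\Omega\otimes L^{-2})\big). \]

\begin{lemma}\label{kernel}
If $\rho(\alpha)=e$, then $|J_\alpha|\ll N+N^3q^{-5e}$.
\end{lemma}

\begin{proof}
Let
\begin{equation}\label{ext}
0\to L^{-1}\to\cW\to\cO_X\to 0
\end{equation}
be the extension with class $\alpha$.  Then $\alpha\in V_R$ if and only if the inclusion $\cO_X(-R)\to\cO_X$ lifts to $\cW$.

A curve over a finite field has line bundles of every degree.  Choose one, $M$, of degree $\lfloor n/2\rfloor+\gamma$.  By the Riemann-Roch theorem there is a nonzero map $M^{-1}\to\cW$.  It does not factor through $L^{-1}$, because $\deg M<n$, so its composite with $\cW\to\cO_X$ is nonzero.  This shows that $e\leq n/2+\gamma$.

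Now choose $R$ of degree $e$ with $\alpha\in V_R$.  The lift $\cO_X(-R)\to\cW$ vanishes nowhere, since otherwise its saturation would give a smaller divisor.  We thus have a second exact sequence
\begin{equation}\label{ext2}
0\to\cO_X(-R)\to\cW\to L^{-1}(R)\to 0.
\end{equation}
Pull back (\ref{ext}) and (\ref{ext2}) by the absolute Frobenius and tensor with $\Omega\otimes L^3$.  Call the middle term $\cW'$.  The connecting map of the first sequence is multiplication by $\alpha^5$, so $J_\alpha$ is a quotient of $H^0(X,\cW')$.  The second sequence then gives
\begin{align*}
\dim J_\alpha &\leq h^0\big(\Omega\otimes L^3(-5R)\big)+h^0\big(\Omega\otimes L^{-2}(5R)\big)\\
&\leq (3n-5e)+\max(5e-2n,0)+O(1),
\end{align*}
where we have used that $3n-5e\geq 0$.  The right-hand side equals $\max(n,3n-5e)+O(1)$.
\end{proof}

\begin{proposition}\label{square}
If $\rho(\alpha)=e$, then
\[ \sum_{A\in U\setminus\{0\}}|W(\alpha,A)|^2\ll N^{2+\varepsilon}\big(N+N^3q^{-5e}\big). \]
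\end{proposition}

\begin{proof}
Expanding the square shows that $|W(\alpha,A)|^2$ is at most $|\cF|$ times the number of $g\in\cF$ such that $\langle fg\alpha^5,A\rangle=0$ for all $f\in\cF$.  By Serre duality, this condition says that $Ag\in J_\alpha$.  There are $O(N)$ pairs $(A,g)$ with $g=0$.  A nonzero element of $J_\alpha$ can be written as $Ag$ in $O(N^\varepsilon)$ ways, since $\dv g$ must be a subdivisor of its divisor.  Now apply Lemma~\ref{kernel}.
\end{proof}

Applying Cauchy's inequality to the sum over $A$, we obtain the following bound.

\begin{corollary}\label{point}
If $\rho(\alpha)=e$, then
\[ \Theta(\alpha)\ll\begin{cases} N^{3+\varepsilon}q^{-5e/2} & \text{if $e<2n/5$,}\\ N^{2+\varepsilon} & \text{if $e\geq 2n/5$.}\end{cases} \]
\end{corollary}

\section{A weight function on $V$}

In this section we approximate the constant function $1$ on $V$ by a function supported on classes with three simple poles.  Put $d=\lceil 12n/71\rceil$.  For large $n$ we have
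\begin{equation}\label{d}
11d/2<n,\qquad 6d>n+2\gamma,\qquad q^{6d}\asymp N^{1+1/71}.
\end{equation}
Let $\cR$ be the set of divisors $R=P_1+P_2+P_3$, where the $P_i$ are distinct closed points of degree $d$.  By the prime number theorem for $X$, we have $|\cR|\asymp q^{3d}/d^3$.  For $R\in\cR$ we identify $V_R$ with ${\mathcal P}_R$ by (\ref{RR}).  Let $V_R^*$ be the set of its elements that have a pole at each $P_i$.  It has cardinality $\phi=(q^d-1)^3$.  Define
\[ w(\alpha)=\frac{|V|}{\phi\,|\cR|}\,\big|\{R\in\cR\mid\alpha\in V_R^*\}\big|, \]
so that $\sum_\alpha w(\alpha)=|V|$.

\begin{lemma}\label{weight}
If $w(\alpha)\neq 0$, then $\rho(\alpha)\geq 2n/5$.  Furthermore,
\[ \sum_{\alpha\in V}|w(\alpha)-1|\ll N^{1-1/142+\varepsilon}. \]
\end{lemma}

\begin{proof}
Suppose that $\alpha\in V_R^*$ also lies in $V_{R'}$, where $\deg R'<n-3d$.  By (\ref{RR}) applied to $R+R'$, the two principal parts representing $\alpha$ coincide.  Thus $R'\geq R$, contradicting $6d>n$.  Hence $\rho(\alpha)\geq n-3d\geq 2n/5$.

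Let $R,R'\in\cR$.  If they are disjoint, then $V_R+V_{R'}=V_{R+R'}=V$ by (\ref{RR}) and (\ref{d}), so
\[ |V_R^*\cap V_{R'}^*|\leq|V_R\cap V_{R'}|=q^{6d}/|V|. \]
If they are distinct but not disjoint, their union has degree at most $5d<n$, and (\ref{RR}) shows that $V_R^*\cap V_{R'}^*=\emptyset$.  It follows that
\begin{align*}
\sum_\alpha\big(w(\alpha)-1\big)^2 &=\sum_\alpha w(\alpha)^2-|V|\\
&\leq\frac{|V|^2}{\phi\,|\cR|}+|V|\bigg(\frac{q^{6d}}{\phi^2}-1\bigg)\ll d^3N^2q^{-6d}+Nq^{-d}.
\end{align*}
This is $O(N^{1-1/71+\varepsilon})$ by (\ref{d}), and Cauchy's inequality finishes the proof.
\end{proof}

\section{The local sums}

Let $k$ be a finite field of characteristic $5$, let $\chi$ be its quadratic character, and let $\tau=\sum_{y\in k}\psi(y^2)$.  We have $\chi(-1)=1$, $\tau^2=|k|$, and $\psi(x^5)=\psi(x)$.  For $\Delta\in k$ put
\[ \sigma(\Delta)=\sum_{y\in k,\ y^2=\Delta}\psi(y). \]
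This is a real number of absolute value at most $2$.  Its Fourier transform $\sum_\Delta\sigma(\Delta)\psi(-\xi\Delta)=\sum_y\psi(y-\xi y^2)$ vanishes at $\xi=0$.  For $\xi\neq 0$ it equals $\tau\chi(\xi)\psi(-1/\xi)$, since $4=-1$ in $k$.  Fourier inversion gives Sali\'e's formula\cite{S},
\begin{equation}\label{salie}
\sum_{z\in k^\times}\chi(z)\psi(-z+\Delta/z)=\tau\sigma(\Delta).
\end{equation}

Let $\Lambda=k[t]/(t^5)$.  We write $a_i$ or $[a]_i$ for the coefficient of $t^i$ in $a\in\Lambda$.  For $a,c\in\Lambda$ define
\[ \kappa(a,c)=\begin{cases}\sigma\big(a_0^5\,[c^2/a]_4\big) & \text{if $a_0\neq 0$,}\\ 0 & \text{if $a_0=0$.}\end{cases} \]

\begin{lemma}\label{local}
If $a_0\neq 0$, then
\[ \sum_{\beta\in k^\times}\sum_{g\in\Lambda}\psi\big(-\beta a_0+[\beta^5ag^2+cg]_4\big)=|k|^3\kappa(a,c). \]
\end{lemma}

\begin{proof}
Put $b=\beta^5a$, a unit of $\Lambda$.  The quadratic form $g\mapsto[bg^2]_4$ has Gram matrix $(b_{4-i-j})_{0\leq i,j\leq 4}$.  The entries with $i+j>4$ are zero, so the determinant is $b_0^5$.  Since $bg^2+cg=b\big(g+c/(2b)\big)^2+c^2/b$, we get
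\[ \sum_{g\in\Lambda}\psi\big([bg^2+cg]_4\big)=\tau^5\chi(\beta a_0)\psi\big(\beta^{-5}[c^2/a]_4\big). \]
Multiply by $\psi(-\beta a_0)$ and sum over $\beta$, making the bijective change of variable $z=(\beta a_0)^5$.  By (\ref{salie}) the result is $\tau^6\kappa(a,c)$.
\end{proof}

For the next lemma we need Weil's estimate in the form given by Bombieri\cite[Theorem 6]{B}.  Let $C$ be a possibly reducible curve of bounded degree in an affine space over $k$, and let $y$ be a linear form.  Suppose that on no geometric irreducible component of $C$ is $y$ of the form $z^5-z$, with $z$ a rational function over $\bar{k}$.  Then the sum of $\psi(y)$ over $C(k)$ is $O(|k|^{1/2})$.

\begin{lemma}\label{corr}
Let $c,\eta^{(1)},\eta^{(2)},\eta^{(3)}$ be units of $\Lambda$, and put $\eta^{(0)}=0$.  Then
\[ \EE_{a\in\Lambda}\prod_{j=0}^3\kappa\big(a+\eta^{(j)},c\big)\ll|k|^{-1/2}, \]
with an absolute implied constant.
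\end{lemma}

\begin{proof}
Let $e_j$ be the constant term of $\eta^{(j)}$.  Let $z$ be an indeterminate and choose $r_j$ in an algebraic closure of $k(z)$ with $r_j^2=(z+e_j)^3$.  The product of the eight expressions $r_0\pm r_1\pm r_2\pm r_3$ is even in each $r_j$, so it is a polynomial $\Pi(z)\in k[z]$ of degree at most $12$.  The field $\bar{k}(z,r_1,r_2,r_3)$ is unramified at $z=0$, because $e_1,e_2,e_3\neq 0$.  It therefore does not contain $r_0=z^{3/2}$, and so $\Pi\neq 0$.

The $a\in\Lambda$ for which $\Pi(a_0)\prod_j(a_0+e_j)=0$ contribute $O(|k|^{-1})$ to the average.  Fix any other value of $a_0$, fix $a_1,a_2,a_3$, and let $x=a_4$ vary.  The expression $a_0^5[c^2/a]_4$ is affine in $a_4$ with slope $-c_0^2a_0^3$.  Hence
\[ \kappa\big(a+\eta^{(j)},c\big)=\sigma(\nu_jx+\nu_j'),\qquad \nu_j=-c_0^2(a_0+e_j)^3\neq 0, \]
where the $\nu_j'$ do not depend on $x$.  The sum over $x$ of the product of these four factors is the sum of $\psi(y_0+y_1+y_2+y_3)$ over the $k$-points of the curve
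\[ C:\quad y_j^2=\nu_jx+\nu_j'\qquad(j=0,1,2,3). \]

This curve has degree at most $16$ and is finite and flat over the $x$-line.  The function field of each geometric component is generated over $\bar{k}(x)$ by square roots of polynomials of degree one, so its ramification index above $x=\infty$ is $2$.  At a place above $x=\infty$, the function $y_0$ has a simple pole and $(y_j/y_0)^2$ takes the value $(a_0+e_j)^3/a_0^3$.  Since $\Pi(a_0)\neq 0$, the function $y_0+y_1+y_2+y_3$ also has a simple pole there.  It is thus not of the form $z^5-z$, and the sum over $x$ is $O(|k|^{1/2})$.
\end{proof}

\section{Proof of Theorem \ref{key}}

We first show that $\Theta$ exhibits cancellation on each of the sets $V_R^*$.

\begin{proposition}\label{arc}
For every $R\in\cR$ we have
\[ \EE_{\alpha\in V_R^*}\Theta(\alpha)\ll N^{2-1/142+\varepsilon}. \]
\end{proposition}

\begin{proof}
Write $R=P_1+P_2+P_3$, and let $U^*$ be the set of $A\in U$ that vanish at none of the $P_i$.  Its complement has $O(Nq^{-d})$ elements.  For $\alpha\in V_R^*$ we have $\rho(\alpha)\geq 2n/5$ by Lemma~\ref{weight}.  Proposition~\ref{square} and Cauchy's inequality then show that the terms $A\notin U^*$ contribute $O(N^{2+\varepsilon}q^{-d/2})$ to $\Theta(\alpha)$, which is acceptable.  It remains to estimate
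\[ \Xi=\frac{1}{\phi}\sum_{A\in U^*}\sum_{\alpha\in V_R^*}\psi\big(-\langle\alpha,A\rangle\big)W(\alpha,A). \]

At each $P_i$ choose a uniformizer $t$, a trivialization of $L$, and an identification of the residue field with $k={\mathbb F}_{q^d}$.  An element $\alpha\in V_R^*$ is given by principal parts $\beta_i/t$ with $\beta_i\in k^\times$.  An element $A\in U$ has expansion $a^{(i)}dt$ modulo $t^5$, with $a^{(i)}\in\Lambda$.  Taking expansions modulo $t^5$ also defines a map $\cF\to\Lambda^3$, which is injective because $15d>2n$.  If $f$ has image $(g^{(1)},g^{(2)},g^{(3)})$, then (\ref{pairing}) gives
\begin{equation}\label{phase}
\langle f^2\alpha^5-\alpha,A\rangle=\sum_{i=1}^3\Tr_{k/\Fq}\Big(\big[\beta_i^5a^{(i)}(g^{(i)})^2\big]_4-\beta_ia_0^{(i)}\Big).
\end{equation}

Every $\Fq$-linear form on $\Lambda^3$ can be written uniquely as
\[ c(g)=\sum_{i=1}^3\Tr_{k/\Fq}[c^{(i)}g^{(i)}]_4,\qquad c^{(i)}\in\Lambda. \]
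Let ${\mathcal C}$ be the affine space of those forms whose restriction to $\cF$ is $\lambda$.  The average $\EE_{c\in{\mathcal C}}\psi(c(g))$ equals $\psi(\lambda(g))$ if $g\in\cF$ and $0$ otherwise.  We use this to extend the sum over $f$ in $W(\alpha,A)$ to all of $\Lambda^3$.  By (\ref{phase}), the sums over $\alpha$ and $g$ then factor over the three points, and Lemma~\ref{local} yields
\begin{equation}\label{poisson}
\Xi=\frac{q^{9d}\,|U|}{\phi}\;\EE_{c\in{\mathcal C}}\;\EE_{A\in U}\,\kappa_1(A)\kappa_2(A)\kappa_3(A),
\end{equation}
where $\kappa_i(A)=\kappa(a^{(i)},c^{(i)})$.  The restriction to $U^*$ has been absorbed into the definition of $\kappa$.

The constant term $c_0^{(3)}$ records the restriction of $c$ to $0\oplus 0\oplus kt^4$.  This subspace meets $\cF$ only in $0$, because $14d>2n$.  Hence $c_0^{(3)}$ is uniformly distributed in $k$ as $c$ runs over ${\mathcal C}$, and the $c$ with $c_0^{(3)}=0$ contribute $O(q^{-d})$ to the double average in (\ref{poisson}).  We claim that for every other $c$,
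\begin{equation}\label{vdc}
\EE_{A\in U}\,\kappa_1(A)\kappa_2(A)\kappa_3(A)\ll q^{-d/8}.
\end{equation}

If $F_1,F_2$ are real functions on $U$ and $F_1$ is invariant under translation by a subspace $U'$, then Cauchy's inequality gives
\begin{equation}\label{cauchy}
\big|\EE_A F_1(A)F_2(A)\big|^2\leq\max|F_1|^2\cdot\EE_{\eta\in U'}\EE_A F_2(A)F_2(A+\eta).
\end{equation}
The function $\kappa_i$ is invariant under $U_i=H^0(X,\Omega\otimes L(-5P_i))$, and $|U_i|\asymp Nq^{-5d}$.  Apply (\ref{cauchy}) with $F_1=\kappa_1$ and $U'=U_1$.  Square the result, use Cauchy's inequality in $\eta_1\in U_1$, and apply (\ref{cauchy}) again with $F_1(A)=\kappa_2(A)\kappa_2(A+\eta_1)$ and $U'=U_2$.  This bounds the fourth power of the left-hand side of (\ref{vdc}) by
\begin{equation}\label{four}
256\;\EE_{\eta_1\in U_1,\,\eta_2\in U_2}\;\EE_A\,\kappa_3(A)\kappa_3(A+\eta_1)\kappa_3(A+\eta_2)\kappa_3(A+\eta_1+\eta_2).
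\end{equation}

For $i=1,2$ the bundle $\Omega\otimes L(-5P_i-P_3)$ has negative degree by (\ref{d}), so evaluation at $P_3$ is injective on $U_i$.  The proportion of pairs for which one of $\eta_1$, $\eta_2$, $\eta_1+\eta_2$ vanishes at $P_3$ is therefore $O(q^{5d}/N)$, and this is $O(q^{-d/2})$ by (\ref{d}).  Since $5d<n$, the map $A\mapsto a^{(3)}$ from $U$ to $\Lambda$ is surjective.  For all the other pairs, Lemma~\ref{corr} thus shows that the inner average in (\ref{four}) is $O(q^{-d/2})$.  This proves (\ref{vdc}).

From (\ref{d}), (\ref{poisson}), and (\ref{vdc}) we conclude that
\[ \Xi\ll q^{6d}Nq^{-d/8}\ll N^{2+1/71-3/142}=N^{2-1/142}. \qedhere \]
\end{proof}

We can now estimate the sum in (\ref{start}).  Since $w(\alpha)=0$ when $\rho(\alpha)<2n/5$, we have
\begin{multline*}
\sum_{\rho(\alpha)\geq n/5}\Theta(\alpha)=\sum_{n/5\leq\rho(\alpha)<2n/5}\Theta(\alpha)\\ +\sum_{\rho(\alpha)\geq 2n/5}\big(1-w(\alpha)\big)\Theta(\alpha)+|V|\;\EE_{R\in\cR}\,\EE_{\alpha\in V_R^*}\Theta(\alpha).
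\end{multline*}
By (\ref{count}) and Corollary~\ref{point}, the first term on the right is
\[ \ll N^{3+\varepsilon}\sum_{e\geq n/5}q^{-e/2}\ll N^{3-1/10+\varepsilon}. \]
The second is $O(N^{3-1/142+\varepsilon})$ by Corollary~\ref{point} and Lemma~\ref{weight}.  The third satisfies the same bound by Proposition~\ref{arc}.  Substituting these estimates into (\ref{start}) proves Theorem~\ref{key}.

\section{Proof of Theorem \ref{main}}

We record two consequences of Theorem~\ref{key}.  The indicator function of an affine subspace ${\mathcal A}\subseteq\cF$ is an average of additive characters with coefficients of absolute value $1$.  Hence, uniformly in ${\mathcal A}$ and $\lambda$,
\begin{equation}\label{affine}
\sum_{f\in{\mathcal A}}\big(m(f)-1\big)\psi\big(\lambda(f)\big)\ll N^{2-1/142+\varepsilon}.
\end{equation}
Next, write $E_f=K(\sqrt{f})$.  If $\dv f$ is reduced, Lemmas~\ref{class} and \ref{major} give $|\Cl_\emptyset(E_f/K)[5]|=1+m(f)$.  Since $m$ is nonnegative, the case $\lambda=0$ of Theorem~\ref{key} implies that, for every $L$ of positive degree,
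\begin{equation}\label{upper}
\sum_{\substack{f\in\cF\setminus\{0\}\\ \dv f\ \text{reduced}}}\big|\Cl_\emptyset(E_f/K)[5]\big|\ll q^{2\deg L}.
\end{equation}

Let $\cF_T$ be the set of $f\in\cF$ such that $\ord_vf\leq 1$ and $K_v[y]/(y^2-f)\cong E_v$ for all $v\in T$.  These conditions depend only on the restriction of $f$ to the divisor $2\sum_{v\in T}v$, so $\cF_T$ is a disjoint union of $O(1)$ affine subspaces.  Let ${\mathcal G}_L$ be the set of nonzero $f\in\cF_T$ with reduced divisor.

\begin{theorem}\label{twisted}
For $n$ large we have $|{\mathcal G}_L|\asymp N^2$, and for every linear form $\lambda$ on $\cF$,
\[ \sum_{f\in{\mathcal G}_L}\Big(\big|\Cl_S(E_f/K)[5]\big|-1-5^{-u}\Big)\psi\big(\lambda(f)\big)\ll N^{2-1/284+\varepsilon}. \]
\end{theorem}

\begin{proof}
Fix $b$.  By the Riemann-Roch theorem, for large $n$ the elements of $\cF_T$ that have no multiple zero of degree at most $b$ form a proportion of $\cF$ that is $\gg\prod_v(1-q^{-2\deg v})>0$, with a constant independent of $b$.  The number of nonzero $f$ with a multiple zero of larger degree is $\ll\sum_{b<e\leq n}q^eq^{2n-2e}\ll N^2q^{-b}$.  Taking $b$ large proves the first assertion.

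Let $B_0$ be the sum of the $u$ places $v\in S$ for which $E_v$ is split.  For $f\in\cF$, let $f^+$ denote $f$ regarded as a section of $L(B_0)^2$, so that $\dv f^+=\dv f+2B_0$.  The quantities $h(f^+)$ and $m(f^+)$ are taken with respect to the bundle $L(B_0)$, whose degree is $n+O(1)$.  If $f\in{\mathcal G}_L$, then $\dv f+B_0$ is reduced.  Lemmas~\ref{class} and \ref{major}, together with the remark following (\ref{chars}), give
\[ \big|\Cl_S(E_f/K)[5]\big|=5^{-u}h(f^+)=1+5^{-u}m(f^+). \]
By M\"obius inversion, the sum in the theorem is therefore $5^{-u}$ times
\begin{equation}\label{mobius}
\sum_{B\geq 0}\mu(B)\sum_{\substack{f\in\cF_T\setminus\{0\}\\ \dv f\geq 2B}}\big(m(f^+)-1\big)\psi\big(\lambda(f)\big).
\end{equation}

Now take $b=n/284$.  Apart from the possible omission of $0$, the sections $f^+$ in each inner sum fill out $O(1)$ disjoint affine subspaces of $H^0(X,L(B_0)^2)$.  Extend $\lambda$ to this space and apply (\ref{affine}).  The terms of (\ref{mobius}) with $\deg B\leq b$ contribute $O(q^bN^{2-1/142+\varepsilon})$.

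For the remaining terms, write $\dv f=D_f+2B_f$ with $D_f$ reduced.  A given $f$ occurs for $O(N^\varepsilon)$ divisors $B$, and only if $\deg B_f>b$.  By Lemma~\ref{class} and (\ref{chars}),
\[ |m(f^+)-1|\leq h(f^+)\ll\begin{cases}N^\varepsilon\,|\Cl_\emptyset(E_f/K)[5]| & \text{if $D_f\neq 0$,}\\ N^\varepsilon & \text{if $D_f=0$.}\end{cases} \]
The $f$ with a given $B_f$ of degree $e$ are the sections of $L(-B_f)^2$ with reduced divisor.  If $e<n$, their total contribution is $O(N^\varepsilon q^{2n-2e})$, by (\ref{upper}) applied to $L(-B_f)$.  The same is true if $e=n$, when there are at most $q-1$ of them.  Summing over $B_f$, we find that the terms of (\ref{mobius}) with $\deg B>b$ contribute $O(N^{2+\varepsilon}q^{-b})$.  Both contributions are $O(N^{2-1/284+\varepsilon})$.
\end{proof}

Each $E\in{\mathcal E}_n$ corresponds to a double cover $\pi:Y\to X$, and $\pi_*\cO_Y=\cO_X\oplus L^{-1}$ for a line bundle $L$ of degree $n$ that is unique up to isomorphism.  The algebra structure is given by a section $f\in{\mathcal G}_L$, unique up to multiplication by a square in $\Fq^\times$.  Thus, as $L$ runs over the $|\Pic^0X|$ classes of degree $n$ and $f$ runs over ${\mathcal G}_L$, the field $E_f$ runs over ${\mathcal E}_n$ exactly $(q-1)/2$ times.  In particular $|{\mathcal E}_n|\asymp q^{2n}$, and Theorem~\ref{main} follows by summing the case $\lambda=0$ of Theorem~\ref{twisted} over $L$.

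Since $\lambda$ is arbitrary, the estimate of Theorem~\ref{twisted} remains valid when $f$ is restricted to any affine subspace of $\cF$.  For $K=\Fq(t)$, this includes discriminants in an arithmetic progression or in a short interval.

\begin{thebibliography}{99}

\bibitem{A} J. Achter.  The distribution of torsion subschemes of abelian varieties.  Available at {\tt arXiv:1404.1809}.

\bibitem{B} E. Bombieri.  On exponential sums in finite fields.  Amer.\ J. Math.\ {\bf 88} (1966), 71--105.

\bibitem{CEZB} B. Cais, J. Ellenberg, and D. Zureick-Brown.  Random Dieudonn\'e modules, random $p$-divisible groups, and random curves over finite fields.  J. Inst.\ Math.\ Jussieu {\bf 12} (2013), 651--676.

\bibitem{CL} H. Cohen and H. W. Lenstra, Jr.  Heuristics on class groups of number fields.  Number theory (Noordwijkerhout, 1983), 33--62, Lecture Notes in Mathematics 1068, Springer, Berlin, 1984.

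\bibitem{CM} H. Cohen and J. Martinet.  \'Etude heuristique des groupes de classes des corps de nombres.  J. Reine Angew.\ Math.\ {\bf 404} (1990), 39--76.

\bibitem{DW} B. Datskovsky and D. Wright.  Density of discriminants of cubic extensions.  J. Reine Angew.\ Math.\ {\bf 386} (1988), 116--138.

\bibitem{DH} H. Davenport and H. Heilbronn.  On the density of discriminants of cubic fields.~II.  Proc.\ Roy.\ Soc.\ London Ser.\ A {\bf 322} (1971), 405--420.

\bibitem{E} J. Ellenberg.  Recent progress around Cohen-Lenstra heuristics.  Available at {\tt arXiv:2606.06024}.

\bibitem{EVW} J. Ellenberg, A. Venkatesh, and C. Westerland.  Homological stability for Hurwitz spaces and the Cohen-Lenstra conjecture over function fields.  Ann.\ of Math.\ (2) {\bf 183} (2016), 729--786.

\bibitem{FW} E. Friedman and L. Washington.  On the distribution of divisor class groups of curves over a finite field.  Th\'eorie des nombres (Quebec, 1987), 227--239, de Gruyter, Berlin, 1989.

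\bibitem{GTW} D. Garton, J. Thunder, and C. Weir.  The distribution of $a$-numbers of hyperelliptic curves in characteristic three.  Available at {\tt arXiv:2403.00120}.

\bibitem{GR} S. Graham and C. Ringrose.  Lower bounds for least quadratic nonresidues.  Analytic number theory (Allerton Park, 1989), 269--309, Progr.\ Math.\ 85, Birkh\"auser, Boston, 1990.

\bibitem{HL} M. Hase-Liu.  A higher genus circle method and an application to geometric Manin's conjecture.  Preprint, 2024.

\bibitem{HW} H. Hasse and E. Witt.  Zyklische unverzweigte Erweiterungsk\"orper vom Primzahlgrade $p$ \"uber einem algebraischen Funktionenk\"orper der Charakteristik $p$.  Monatsh.\ Math.\ Phys.\ {\bf 43} (1936), 477--492.

\bibitem{HB} D. R. Heath-Brown.  Hybrid bounds for Dirichlet $L$-functions.  Invent.\ Math.\ {\bf 47} (1978), 149--170.

\bibitem{J} M. Jutila.  A variant of the circle method.  Sieve methods, exponential sums, and their applications in number theory (Cardiff, 1995), 245--254, London Math.\ Soc.\ Lecture Note Ser.\ 237, Cambridge Univ.\ Press, Cambridge, 1997.

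\bibitem{LL} A. Landesman and I. Levy.  The Cohen-Lenstra moments over function fields via the stable homology of non-splitting Hurwitz spaces.  Available at {\tt arXiv:2410.22210}.

\bibitem{M} R. Munshi.  Shifted convolution sums for $GL(3)\times GL(2)$.  Duke Math.\ J. {\bf 162} (2013), 2345--2362.

\bibitem{P} L. Pierce.  A bound for the $3$-part of class numbers of quadratic fields by means of the square sieve.  Forum Math.\ {\bf 18} (2006), 677--698.

\bibitem{S} H. Sali\'e.  \"Uber die Kloostermanschen Summen $S(u,v;q)$.  Math.\ Z. {\bf 34} (1932), 91--109.

\bibitem{W} M. M. Wood.  Cohen-Lenstra heuristics and local conditions.  Available at {\tt arXiv:1710.01350}.

\end{thebibliography}
\end{document}
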